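# On the Power of a Few More Choices: Balls, Bins, and Arbitrary Independent Demand

Claude

*Autonomous unpublished manuscript*

**Abstract.** Classical guarantees for flexible load balancing rely on symmetric, stationary demand. We study the end-of-horizon maximum load on $N$ bins assuming only that arrivals are independent, with known distributions. A ball may accept any set of bins, its size may depend on the bin, and its distribution may change in every period. We show that the optimal ratio between the expected maximum load of an online policy and that of the best allocation in hindsight is $\Theta(\log\log N)$. To our knowledge, the best earlier bound in this generality was $O(\log N/\log\log N)$, and a doubly logarithmic bound for arbitrary distributions was known only for identically distributed unit balls with two options each. The result follows from a stronger one: every hindsight plan that keeps loads below $K$ can be imitated online with loads $O(K\log\log N)$, while the probability of each individual decision grows by a factor of at most $1+o(1)$. The policy therefore pays asymptotically no more than the plan for diversions, discounts and lost sales, however these are priced. It examines $1+o(1)$ options per ball on average.

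## 1. Introduction

When $N$ balls are thrown into $N$ bins, giving each ball two random options lowers the maximum load from $\Theta(\log N/\log\log N)$ to $\Theta(\log\log N)$ (Azar et al. 1999). Freund, Hssaine and Zhao (2023) observed that in operations the load often matters only at a deadline, and that each diversion from a preferred bin has a price. For a fixed number of symmetric bins and $T$ balls, they showed that $\Theta(\sqrt T)$ late diversions are necessary and sufficient for balance at the deadline. They left open what can be achieved when preferences and flexibility vary over time, and when the acceptable bins are restricted or correlated. These features are common in their motivating applications.

*Workforce scheduling.* Qualifications and rest rules determine which shifts a worker can take. Some workers can take one shift and others dozens.

*Delivery windows.* Customers tend to accept neighboring windows, and late customers are less flexible than early ones. The work that an order adds depends on the route that serves it.

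*Opaque selling.* Customers accept substitutes only within their own subsets of a large catalog. The discount required varies by customer and product.

In such systems the least loaded acceptable bin can be a poor choice, since it may be the last resort of many future arrivals. This leads to the question we address:

> *Under arbitrary independent demand, how close can an online policy come to a planner who sees all arrivals in advance, both in maximum load and in the cost of the flexibility it uses?*

### 1.1. Our Contributions

**Imitating any hindsight plan.** Fix any rule that sees all arrivals and keeps every load at most $K$, possibly by turning balls away. Theorem 1 gives an online policy with maximum load $O(K\log\log N)$. For every period, type and option, the policy selects that option with at most $1+o(1)$ times the probability that the rule does. The constants do not depend on the horizon, the distributions, or the number of acceptable bins.

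The policy delays its search for alternatives. A ball first receives one proposal, obtained by simulating the plan, and receives more only if the proposed bin is already crowded. The number of proposals is squared whenever a group of interacting balls finds its current options insufficient. The main difficulty is that a rare local event can then direct balls toward a bin that the plan uses sparingly, and many such events could flood that bin. We show that the improbability of these events pays for all the options they unlock.

**The optimal competitive ratio.** When every ball must be placed, we obtain an expected maximum load within $O(\log\log N)$ of the hindsight optimum (Theorem 2). In scheduling terms, this is a prophet inequality for makespan on unrelated machines. The order is optimal already for two uniform choices (Azar et al. 1999). Proposition 1 shows that the same factor is needed when the optimum is as large as $\sqrt{\log N}$, so the loss cannot be made an additive $O(\log\log N)$.

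**Costly flexibility.** Corollary 1 achieves $1+o(1)$ times the hindsight cost, for arbitrary nonnegative costs, in polynomial time.

**Paper organization.** Section 2 gives the model, Section 3 the policy and its guarantee, and Section 4 the applications. Complete proofs are in the appendices.

### 1.2. Related Work

**Balls-into-bins with restricted choices.** Kenthapadi and Panigrahy (2006), Peres et al. (2015) and Bansal and Feldheim (2022) study pairs of options drawn from regular graphs. Godfrey (2008) treats large option sets under a balance condition. The closest result to ours is that of Bansal, Prabhu, Singla and Sundaram (2026), who obtain an $O(\log\log N)$ ratio for i.i.d. edges of an arbitrary known graph. Theorem 2 removes the restrictions to two options, unit sizes and identical distributions.

**Online load balancing.** Against adversarial arrivals the optimal ratio is $\Theta(\log N)$ (Azar et al. 1995, Aspnes et al. 1997). Random order still forces $\Omega(\sqrt{\log N})$ (Im et al. 2024). With known distributions, randomized rounding (Raghavan and Thompson 1987) gives $O(\log N/\log\log N)$. Ratios near one are possible when all sizes are much smaller than the capacity divided by $\log N$ (Devanur et al. 2019).

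Lattanzi et al. (2020) and Li and Xian (2021) round fractional allocations online with a loss polynomial in $\log\log N$. Their input must be balanced on the *realized* sequence. A known distribution directly supplies only an allocation that is balanced in expectation.

**Techniques.** Several of our ingredients are borrowed. Manshadi et al. (2012) sample decisions from the hindsight optimum, and Czumaj and Stemann (2001) let the number of probes depend on the loads observed. Confining the difficult balls to small components goes back to Beck (1991), and is also used in the rounding papers above. Our counting is in the tradition of witness trees (see Vöcking 2003), and our placement step modifies the exponential potential of Aspnes et al. (1997). The new elements are the rule for enlarging option sets and the accounting that controls it.

## 2. Preliminaries

**The process.** There are $N\ge3$ bins and $T$ periods. Ball $t$ has a type $\theta_t$. Types are independent, with known, finitely supported distributions that may depend on $t$.

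A type $\theta$ has size $p(\theta,i)\in[0,\infty]$ in bin $i$. Infinite size means that the bin is unacceptable, and every type accepts some bin. A type with all sizes zero represents a period without demand. There is also an *outside option* $0$, with $p(\theta,0)=0$.

An online policy $\pi$ observes $\theta_t$ and irrevocably selects $A^\pi(t)\in\{0,1,\dots,N\}$. Its maximum load is
$$
\mathrm{Max}^\pi=\max_{i\in[N]}\ \sum_{t=1}^T p(\theta_t,i)\,\mathbf 1\{A^\pi(t)=i\}.
$$

**Objective.** A *hindsight plan* $\sigma$ makes the same decisions, possibly at random, after seeing all types. It has *capacity* $K>0$ if $\mathrm{Max}^\sigma\le K$ always. Its *marginals* are
$$
q_t(i\mid\theta)=\mathbb P\big(A^\sigma(t)=i\mid\theta_t=\theta\big).
$$
For such a plan, $p(\theta,i)\le K$ whenever $q_t(i\mid\theta)>0$, and
$$
\sum_t\mathbb E\big[p(\theta_t,i)\,q_t(i\mid\theta_t)\big]\le K\qquad\text{for all }i\in[N].\tag{1}
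$$
We seek a policy with nearly the same marginals and a small maximum load. We also write $\mathrm{OPT}$ for the smallest maximum load attainable in hindsight without the outside option.

**Discussion of modeling assumptions.** A type can encode a preferred bin, whether the ball is flexible, and any joint law for its acceptable bins. Unequal capacities can be absorbed into the sizes. Independence across periods cannot simply be dropped, since the $\Omega(\log N)$ bound of Azar et al. (1995) holds for a known distribution over sequences.

Our guarantees are multiplicative and are most informative when there are many bins with few balls each. They do not imply the additive gap that Freund et al. (2023) obtain for symmetric demand and fixed $N$.

**Technical notation.** Logarithms are natural, $[N]=\{1,\dots,N\}$, and $0\cdot\infty=0$. All implied constants are absolute, and we have not optimized them.

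## 3. Optimality of Escalating Flexibility

### 3.1. Warm-Up: A Lower Bound and a Non-Adaptive Policy

We first identify the loss that no policy can avoid. The proof is in Appendix B.

**Proposition 1.** *For all sufficiently large $N$ and every integer $1\le K\le\sqrt{\log N}$, there is an instance with unit-size balls and $\mathbb E[\mathrm{OPT}]\le K+1$ on which every online policy that places all balls has*
$$
\mathbb P\big(\mathrm{Max}^\pi\ge\lfloor K\log\log N/10\rfloor\big)\ge1/2.
$$

The simplest way to imitate a plan is to draw $A^\pi(t)$ from $q_t(\cdot\mid\theta_t)$. Such a draw is obtained by resampling the other $T-1$ types and running the plan. This policy has exactly the right marginals. By (1) and a Chernoff bound, its expected maximum load is $O(K\log N/\log\log N)$.

That bound is tight, because independent draws discard the plan's coordination between balls. For example, if the plan places $N$ fully flexible unit balls by a uniformly random permutation, the policy is the one-choice process. We next restore coordination for the few balls that need it.

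### 3.2. The Escalation Policy

Scale sizes so that $K=1$, and set
$$
\ell=\lceil\log N\rceil+60,\quad s=\ell^3,\quad D=48\log s+2,\quad B=136,\quad\kappa=16(B+1).
$$
The proposal budgets are $m_0=1$ and $m_j=s^{4\cdot2^j}$ for $j\ge1$. Let $J$ be the least integer with $s^{2^J}\ge e^\ell$. Then $1\le J\le\log_2(2\ell)$ and $m_J\le e^{8\ell}=O(N^8)$.

**Proposals and cells.** A *proposal* for ball $t$ is generated as follows. Draw $i$ from $q_t(\cdot\mid\theta_t)$ and let $p=p(\theta_t,i)$.

- If $p>0$, draw $U$ uniformly from $(0,1]$ and output the *cell* $\big(i,\lceil U/(ps^2)\rceil\big)$.
- If $p=0$, output a private cell reserved for ball $t$ and option $i$.

Placing a ball in a cell means selecting the corresponding option. We write $p_{tc}\le1$ for the size of ball $t$ in a proposed cell $c$.

Cells serve only to separate very small balls. Any proposal with $p\ge s^{-2}$ is the *primary cell* $(i,1)$, so on a first reading cells can be identified with bins. A proposal is *large* if $p>1/\ell$.

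**Flex sets and levels.** Given its type, each ball has a sequence of independent proposals, generated as needed. Let $\mathcal F_j(t)$ consist of the first $s$ distinct cells among its first $m_j$ proposals, or all of them if there are fewer. These sets increase with $j$, and $\mathcal F_0(t)$ contains only the first proposal.

Each cell has a level $\mathrm{lev}(c)$, initially zero. To *raise $c$ to $j$* is to replace its level by $\max\{\mathrm{lev}(c),j\}$. The policy designates some primary cells as *origins* and some balls as *overflow balls*. An overflow ball receives a level $j_t$ and a flex set $\mathcal F(t)=\mathcal F_{j_t}(t)$.

**Components and clusters.** Form a graph on the origins, the overflow balls and the cells in their flex sets, joining each ball to its flex set. Its connected components are called *components*.

The *cluster* of an overflow ball is its connected component when only balls of its own level are retained. A cluster is *$B$-feasible* if its balls can be split fractionally over their flex sets with load at most $B$ on each cell.

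Finally, let $x_c$ be the total size placed in cell $c$ in Step 5 below, and define
$$
\psi_c=\exp\big(x_c/\kappa-\mathrm{lev}(c)\big).
$$

> **Algorithm 1 (Escalation policy).** In period $t$:
>
> 1. Draw the first proposal, with option $i$. If the policy has halted, or the proposal is not large, or the *base load* of $i$ is below $D$, accept the proposal and end the period. The base load of a bin is the total size of the large proposals it has accepted in this step.
> 2. Otherwise $t$ is an overflow ball. Make $(i,1)$ an origin, if it is not one already, and raise it to $1$.
> 3. Let $j_t$ be the least $j\ge1$ such that every cell of $\mathcal F_j(t)$ has level at most $j$. Add $t$ to the graph and raise every cell of $\mathcal F(t)$ to $j_t-1$.
> 4. If the component of $t$ has more than $s$ balls, halt, accept the first proposal, and end the period.
> 5. Place $t$ in a cell $c\in\mathcal F(t)$ minimizing $\psi_c\,(e^{p_{tc}/\kappa}-1)$.
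> 6. If the cluster of $t$ is not $B$-feasible, *close* it by raising all its cells to $j_t+1$. If a cluster of level $J$ is closed, halt.

Halting is a safeguard, after which all balls follow their first proposals. Until then all levels are at most $J$, so Step 3 finds some $j_t\le J$.

**Theorem 1.** *Let $\varepsilon_N=(60+\log N)^{-100}$. For every instance and every hindsight plan of capacity $K$, the escalation policy $\pi$ satisfies the following.*

*(i) $\mathrm{Max}^\pi=O(K\log\log N)$, both in expectation and with probability at least $1-N^{-10}$.*

*(ii) For every period $t$, type $\theta$ and option $i\in\{0,\dots,N\}$,*
$$
\mathbb P\big(A^\pi(t)=i\mid\theta_t=\theta\big)\le(1+\varepsilon_N)\,q_t(i\mid\theta).
$$

*(iii) Each ball draws at most $1+\varepsilon_N$ proposals in expectation, and $O(N^8)$ in the worst case.*

We outline the argument here and give the full proof in Appendix C.

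*Proof sketch.* The plan's actual decision for a ball is distributed like one more proposal. A level-$j$ flex set is therefore very likely either to contain that decision or to contain $s$ distinct cells. In both cases a small group of balls is easy to place. Hence closing a level-$j$ cluster requires an event of probability $s^{-\Omega(2^j)}$.

To bound the probability of a component, we explore it from a fixed cell. Finding a ball through one of its first $m_j$ proposals costs a factor $s^{O(2^j)}$ in the union bound. We prove deterministically that every component has an exploration whose cost is covered by its origins and closed clusters, with a surplus that grows with the level of the starting cell. Large components and high levels are thus unlikely. This also yields (ii) and (iii).

It remains to place the overflow balls. Treating the $J$ levels separately would give load $O(J\log s)$, which is too large by a factor $\log\log N$. Step 3 ensures that each cell serves only two consecutive levels at a time. A single potential then handles all levels and gives load $O(J+\log s)$. ∎

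## 4. Applications: Maximum Load and Costly Flexibility

### 4.1. Competing with the Hindsight Optimum

The optimal hindsight allocation has a random maximum load, so it is not directly a plan of small capacity. However, it can be replaced by a plan of capacity $4\,\mathbb E[\mathrm{OPT}]$ that turns away at most two balls in expectation. Part (ii) of Theorem 1 transfers this property to the online policy.

**Theorem 2.** *For every instance there is an online policy that places all balls and satisfies*
$$
\mathbb E[\mathrm{Max}^\pi]\le O(\log\log N)\cdot\mathbb E[\mathrm{OPT}].
$$
*It runs in polynomial time, given samplers for the types and a constant-factor estimate of $\mathbb E[\mathrm{OPT}]$.*

The proof is in Appendix D. Together with Proposition 1, this determines the optimal ratio up to a constant factor.

### 4.2. Diversions, Discounts and Lost Sales

Suppose that selecting option $i$ for type $\theta$ in period $t$ has a finite cost $c_t(\theta,i)\ge0$. Let $V(K)$ be the expected cost of the cheapest hindsight allocation with all loads at most $K$, with the outside option allowed.

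**Corollary 1.** *Given samplers for the types, there is a polynomial-time online policy with expected cost at most $(1+\varepsilon_N)V(K)$. Its maximum load is $O(K\log\log N)$, both in expectation and with probability at least $1-N^{-10}$.*

*Proof.* The algorithm of Shmoys and Tardos (1993) finds in polynomial time an allocation with loads at most $2K$ that costs no more than the cheapest allocation with loads at most $K$. Use it as the plan, treating the outside option as a bin in which all sizes are zero. Multiplying Theorem 1(ii) by $\mathbb P(\theta_t=\theta)\,c_t(\theta,i)$ and summing bounds the cost. Each proposal takes one run of the plan, and Step 6 is a linear program on at most $s$ balls. ∎

With unit cost on non-preferred bins, the corollary bounds the number of diversions. For opaque selling over a fixed season, let product $i$ have stock $S_i$, give each acceptable sale size $1/S_i$, and take $K=1$. Let the costs be discounts and lost margins. A retailer holding $O(\log\log N)$ times this stock then avoids a stockout with high probability. Her expected cost is at most $1+o(1)$ times that of a clairvoyant retailer holding the original stock.

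## 5. Conclusion

The $\log\log N$ guarantee associated with two uniform choices holds, relative to hindsight, for every system of independent arrivals. It can be attained with almost no additional cost of flexibility.

Two questions remain. Our policy draws polynomially many samples from each arrival distribution, and we do not know how few would suffice. Our analysis also uses the fact that each option consumes one bin. Options that consume several resources, such as routes or bundles, would need a replacement for Lemma 4.

## References

Aspnes J, Azar Y, Fiat A, Plotkin S, Waarts O (1997). On-line routing of virtual circuits with applications to load balancing and machine scheduling. *J. ACM* 44(3).

Azar Y, Broder AZ, Karlin AR, Upfal E (1999). Balanced allocations. *SIAM J. Comput.* 29(1).

Azar Y, Naor J, Rom R (1995). The competitiveness of on-line assignments. *J. Algorithms* 18(2).

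Bansal N, Feldheim O (2022). The power of two choices in graphical allocation. *STOC*.

Bansal N, Prabhu M, Singla S, Sundaram SM (2026). Online graph balancing and the power of two choices. arXiv:2604.04159.

Beck J (1991). An algorithmic approach to the Lovász local lemma, I. *Random Structures & Algorithms* 2(4).

Czumaj A, Stemann V (2001). Randomized allocation processes. *Random Structures & Algorithms* 18(4).

Devanur NR, Jain K, Sivan B, Wilkens CA (2019). Near optimal online algorithms and fast approximation algorithms for resource allocation problems. *J. ACM* 66(1).

Freund D, Hssaine C, Zhao J (2023). On the power of delayed flexibility: Balls, bins, and a few opaque promotions. arXiv:2306.01968.

Godfrey PB (2008). Balls and bins with structure: Balanced allocations on hypergraphs. *SODA*.

Good IJ (1953). The population frequencies of species and the estimation of population parameters. *Biometrika* 40.

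Im S, Kumar R, Li S, Petety A, Purohit M (2024). Online load and graph balancing for random order inputs. *SPAA*.

Kenthapadi K, Panigrahy R (2006). Balanced allocation on graphs. *SODA*.

Lattanzi S, Lavastida T, Moseley B, Vassilvitskii S (2020). Online scheduling via learned weights. *SODA*.

Li S, Xian J (2021). Online unrelated machine load balancing with predictions revisited. *ICML*.

Manshadi VH, Oveis Gharan S, Saberi A (2012). Online stochastic matching: Online actions based on offline statistics. *Math. Oper. Res.* 37(4).

Peres Y, Talwar K, Wieder U (2015). Graphical balanced allocations and the $(1+\beta)$-choice process. *Random Structures & Algorithms* 47(4).

Raghavan P, Thompson CD (1987). Randomized rounding. *Combinatorica* 7(4).

Reimer D (2000). Proof of the van den Berg–Kesten conjecture. *Combin. Probab. Comput.* 9(1).

Shmoys DB, Tardos É (1993). An approximation algorithm for the generalized assignment problem. *Math. Programming* 62.

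Talagrand M (1995). Concentration of measure and isoperimetric inequalities in product spaces. *Publ. Math. IHÉS* 81.

Vöcking B (2003). How asymmetry helps load balancing. *J. ACM* 50(4).

## Appendix A. Useful Bounds

We use three known inequalities.

**Lemma 1 (Chernoff bounds).** *Let $Y$ be a sum of independent $[0,1]$-valued variables with $\mathbb EY\le a$. Then*
$$
\mathbb P(Y\ge u)\le e^{2a-u},\qquad\mathbb P(Y\ge2a)\le e^{-a/3},\qquad\mathbb P(Y\le\mathbb EY/2)\le e^{-\mathbb EY/8}.
$$

For the next two lemmas, let $\omega=(\omega_1,\dots,\omega_T)$ have independent, finitely supported coordinates. An event *occurs on* $W\subseteq[T]$ if it contains every outcome that agrees with $\omega$ on $W$. Events *occur disjointly* if they occur on pairwise disjoint sets, which may depend on $\omega$.

**Lemma 2 (Reimer 2000).** *The probability that $E_1,\dots,E_k$ occur disjointly is at most $\prod_r\mathbb P(E_r)$. The events need not be distinct.*

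The published statement is for two events, and the general case follows by induction.

**Lemma 3 (Talagrand 1995, Theorem 3.1.1).** *For an event $E$ of positive probability, let*
$$
f(\omega)=\min_{y,z\in E}\big|\{t:\omega_t\notin\{y_t,z_t\}\}\big|.
$$
*Then $\mathbb E[2^f]\le\mathbb P(E)^{-2}$.*

## Appendix B. Proof of Proposition 1

Let $n=\lfloor N/2\rfloor$ and $R=\lfloor K\log\log N/10\rfloor$. For $k\in[R]$, define
$$
y_k=4\log(4R)\,(1+4/K)^{k-1},\qquad\rho_k=e^{-y_k},\qquad a_k=n\rho_k(R\rho_k)^K.
$$
Since $y_R\le4\log(4R)(\log N)^{0.4}$, we have $(K+1)y_R=o(\log N)$. Hence $a_k\ge\sqrt n$ for large $N$.

There are $n$ *front bins* and $R$ disjoint *pools*. Pool $k$ has $\lceil2a_k\rceil\le3a_k$ bins, so the pools use at most $3Rn\rho_1\le n$ bins in total. Arrivals come in $R$ rounds, each with one period per front bin. In round $k$, the period of front bin $u$ brings a unit ball with probability $\rho_k$. This ball accepts $u$ and all bins of pool $k$.

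**Hindsight.** Keep at each front bin its last $K$ balls, and send the others to their pools. A given front bin sends a ball to pool $k$ with probability at most $\rho_k(R\rho_k)^K$, independently of the other front bins. By Lemma 1, with probability at least $1-Re^{-\sqrt n/3}$ no pool receives more balls than it has bins. In that case $\mathrm{OPT}\le K$. Since $\mathrm{OPT}\le R$ always, $\mathbb E[\mathrm{OPT}]\le K+1$.

**Online.** Let $g_k=n\prod_{i\le k}(\rho_i/4)$, with $g_0=n$. We have $\rho_i/4\ge\rho_i^2$ and $\sum_{i<k}y_i\le Ky_k/4$, so $g_{k-1}\ge n\rho_k^{K/2}$. Also $R\sqrt{\rho_k}\le1/(16R)$. Therefore
$$
g_{k-1}\rho_k\ \ge\ \frac{a_k}{(R\sqrt{\rho_k})^K}\ \ge\ 16Ra_k.
$$

Suppose that at least $g_{k-1}$ front bins have load $k-1$ before round $k$. Except with probability $e^{-2\sqrt n}$, at least $g_{k-1}\rho_k/2$ of them see an arrival in that round. Unless a pool bin reaches load $R$, at most $3Ra_k\le g_{k-1}\rho_k/4$ of these balls go to the pool. At least $g_k$ front bins then have load $k$.

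Since $g_R>0$, induction shows that some bin reaches load $R$ with probability at least $1-Re^{-2\sqrt n}$. ∎

## Appendix C. Analysis of the Escalation Policy

Throughout, $K=1$. Let $\omega_t$ consist of $\theta_t$ and the first $m_J$ proposals of ball $t$. These variables are independent and finitely supported. With a fixed tie-breaking rule, they determine the run of the policy.

A proposal of size $p>0$ in bin $i$ selects any given cell of that bin with probability at most $ps^2$. Thus (1) gives, for every cell $c$ and bin $i$,
$$
\sum_t\mathbb P(\text{the first proposal of }t\text{ is }c)\le s^2,\tag{2}
$$
$$
\sum_t\mathbb P(\text{the first proposal of }t\text{ is large and in bin }i)\le\ell.\tag{3}
$$
For private cells, (2) is immediate.

Three facts hold up to and including the moment of halting.

**(F1)** *Every component has an origin and at most $s^3$ cells.* The first proposal of an overflow ball is an origin. Before Step 3, each component has at most $s$ balls and hence at most $s^2$ cells. Step 3 joins at most $s$ components or new cells.

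**(F2)** *Closed clusters have at most $s$ balls each and share no balls.* A cluster is closed only after Step 4 is passed. Once a level-$j$ cluster is closed, its cells have level above $j$, so no later level-$j$ ball can join it.

**(F3)** *For each $j$, the level-$j$ balls placed in Step 5 can be split over their flex sets with load at most $B+1$ per cell.* Consider the clusters formed by these balls, which have disjoint sets of cells. An open cluster is $B$-feasible. A closed cluster consists of one ball together with previously open clusters.

### C.1. Sampled flex sets are rarely insufficient

Let $S$ be a fixed set of primary cells, and let $1\le j\le J$. Define $E_j(S)$ as the event that there is a set $W$ of at most $s$ balls such that:

- every ball of $W$ has a large first proposal in $S$; and
- no placement of the balls $t\in W$ in their sets $\mathcal F_j(t)$ has all cell loads at most $2$.

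This event occurs on any such $W$.

**Lemma 4.** *If $|S|\le s^3$, then $\mathbb P(E_j(S))\le s^{-2^j}$.*

*Proof.* Run the plan on the actual types. Convert its decision for ball $t$ into a cell $z_t$ in the same way as for a proposal, using independent randomness. Call $t$ *missed* if $|\mathcal F_j(t)|<s$ and $z_t\notin\mathcal F_j(t)$.

We use the leave-one-out argument behind the missing-mass estimate of Good (1953). Condition only on $\theta_t$ and the first proposal of $t$. Then $z_t$ and proposals $2,\dots,m_j$ are $m_j$ i.i.d. variables. If $t$ is missed, these variables take at most $s$ distinct values and the value of $z_t$ appears exactly once. In any outcome with at most $s$ distinct values, at most $s$ of the variables have a unique value. By symmetry, $t$ is missed with conditional probability at most $s/m_j$.

By (3), the probability that some ball with a large first proposal in $S$ is missed is at most
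$$
|S|\,\ell s/m_j\le s^{5-4\cdot2^j}\le s^{-2^j}.
$$

Suppose that no such ball is missed, and take any set $W$ of at most $s$ of them. Place those with $|\mathcal F_j(t)|<s$ in their cells $z_t$. This creates load at most $1$, since the plan has capacity $1$. Each remaining ball has $s$ cells to choose from, so these balls can be placed in distinct cells. All loads are then at most $2$. ∎

### C.2. Every component can be explored cheaply

Let $C$ be a component and $c$ one of its cells. A *route from $c$* is a possibly empty sequence $(t_1,i_1),\dots,(t_k,i_k)$, where each $t_r$ is a ball of $C$ and $0\le i_r\le j_{t_r}$. Its *reached sets* are
$$
R_0=\{c\},\qquad R_r=R_{r-1}\cup\mathcal F(t_r).
$$
We require that $\mathcal F_{i_r}(t_r)$ meet $R_{r-1}$ for every $r$, and that $R_k$ contain all origins of $C$. The *price* of the route is $\sum_r2^{i_r}$. Let $\mathrm{price}(c)$ be the least price of a route from $c$.

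Let $h(C)$ be the number of origins in $C$. Let $z(C)$ be the sum of $2^j$ over the closed clusters in $C$, where $j$ is the level of the cluster. Set $w(C)=4h(C)+4z(C)$.

**Lemma 5.** *After every step, up to and including the moment of halting, each cell $c$ of each component $C$ satisfies*
$$
\mathrm{price}(c)\le w(C)-2^{\mathrm{lev}(c)+1}.\tag{4}
$$

*Proof.* We first note that a route can be extended to reach any specified cell of its component at extra price at most $1$. If the cell is an origin, it is already reached. Otherwise it lies in some $\mathcal F(t')$, and we append $(t',0)$. This is allowed because $\mathcal F_0(t')$ consists of an origin.

We now check the three steps that can affect (4).

*Step 2 creates an origin $u$.* If $u$ is new to the graph, it forms a component with $w=4$, price $0$ and level $1$, so (4) holds.

Otherwise $w$ increases by $4$. Each price increases by at most $1$, by the observation above. Only the level of $u$ can change, from $0$ to $1$, and this increases the subtracted term by $2$. So (4) is preserved.

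*Step 3 adds a ball $t$ of level $j$.* Let $C_1,\dots,C_d$ be the old components meeting $\mathcal F(t)$. The merged component has $w=\sum_aw(C_a)$. Let $c_a$ be a cell of highest level in $C_a\cap\mathcal F(t)$, and let $e_a$ be its level before the step. Before the step we also have:
$$
\text{for each }1\le i\le j,\ \text{ the set }\mathcal F_{i-1}(t)\text{ contains a cell of level at least }i.\tag{5}
$$
For $i=1$ this follows from Step 2, and for $i\ge2$ from the minimality of $j$. Cells of positive level belong to the graph, so in particular $\max_ae_a\ge j$.

First let $c\in\mathcal F(t)$. Start with $(t,j)$ and append cheapest old routes from $c_1,\dots,c_d$. The price is at most
$$
2^j+\sum_a\big(w(C_a)-2^{e_a+1}\big)\le w-2^j.
$$
This proves (4) for all cells that enter the graph or change level in this step, since their new level is $j-1$.

Next let $c\in C_a$ keep its level. If $d=1$, its old route remains valid. If $d\ge2$, let $i$ be the least index for which $\mathcal F_i(t)$ meets $C_a$. Follow a cheapest old route from $c$ and extend it to a cell of $\mathcal F_i(t)\cap C_a$. Then append $(t,i)$, followed by cheapest old routes from all $c_b$ with $b\ne a$. The price is at most
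$$
w-2^{\mathrm{lev}(c)+1}+\Big(1+2^i-\sum_{b\ne a}2^{e_b+1}\Big).
$$
Some $b\ne a$ has $e_b\ge i$. This is trivial for $i=0$. For $i\ge1$ it follows from (5), because $\mathcal F_{i-1}(t)$ does not meet $C_a$. The term in parentheses is therefore at most zero.

*Step 6 closes a level-$j$ cluster.* Prices do not change, and they were at most the old value of $w$. That value increases by $2^{j+2}$, which is the amount required for the cells whose level becomes $j+1$. ∎

### C.3. Large components and high levels are unlikely

**Lemma 6.** *Fix a cell $c$ and integers $j\ge0$ and $h_0\ge1$. The probability that, at some moment up to and including halting, $c$ has level at least $j$ and lies in a component with at least $h_0$ origins is at most*
$$
4\,s^{-22\cdot2^j-h_0}.
$$

*Proof.* Suppose that this happens, with component $C$. Let $S$ be its set of origins, $h=|S|$ and $z=z(C)$. Take a cheapest route from $c$. By Lemma 5, its price is at most
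$$
P=4h+4z-2^{j+1}.
$$
Each step of this route reaches a new cell, since otherwise it could be deleted. In particular, its balls are distinct.

**Extracting disjoint events.** For $u\in S$, let $H_u$ be the event that the large first proposals at $u$ have total size at least $D$. It occurs on the balls forming the base load of that bin. These sets of balls are pairwise disjoint and contain no overflow ball. By (1) and Lemma 1,
$$
\mathbb P(H_u)\le e^{2-D}=s^{-48}.\tag{6}
$$

Now take a closed cluster $Q$ of level $k$ in $C$. It is not $B$-feasible. By linear programming duality, there is a probability vector $y$ on its cells such that
$$
\sum_{t\in Q}\phi_t>B,\qquad\text{where }\phi_t=\min_{c'\in\mathcal F(t)}y_{c'}\,p_{tc'}\in[0,1].
$$
If a ball $t\in Q$ is on the route and first reaches the cell $c'$, then $\phi_t\le y_{c'}$. These cells are distinct, so the route's balls contribute at most $1$ to the sum. The other balls of $Q$ contribute more than $135$.

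From these other balls, greedily form $45$ disjoint groups, each with $\phi$-sum in $(2,3]$. Any placement of a group in its flex sets has $y$-weighted average load above $2$. By (F2), the event $E_k(S)$ occurs on each group.

The following therefore all occur disjointly:

- the values $\omega_t$ of the route's balls;
- the events $H_u$ for $u\in S$;
- $45$ copies of $E_k(S)$ for each closed cluster of level $k$.

We apply Lemma 2 and sum over all possibilities, first for fixed $h$ and $z$ with $P\ge0$.

**Counting routes.** Describe each step by its period $t$, the value of $\omega_t$, its index $i$ and the level $j_t$. These data determine the reached sets, which by (F1) we may restrict to have at most $s^3$ cells. Give a description the weight equal to the product of the probabilities of its values $\omega_t$.

Given the preceding steps, one of the first $m_i$ proposals of the next ball must lie in the reached set. By (2), the total weight of all possible next steps with index $i$ is at most
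$$
J\cdot m_i\cdot s^3\cdot s^2\le s^{10\cdot2^i}.
$$
At most $2^a$ index sequences have price $a$. Hence all routes of price at most $P$ have total weight at most
$$
\sum_{a=0}^P(2s^{10})^a\le s^{11P}.
$$

**Counting origins and clusters.** Given the route, $S$ is a subset of the final reached set, so there are at most $s^{3h}$ choices. By (6), the events $H_u$ contribute a factor $s^{-48h}$.

There are at most $2^z$ ways to specify the number of closed clusters at each level. By Lemma 4, their events contribute a factor at most $s^{-45z}$.

Altogether, the probability is at most
$$
\sum_{h\ge h_0}\sum_{z\ge0}s^{11(4h+4z-2^{j+1})}\,s^{-45h}\,2^zs^{-45z}
=s^{-22\cdot2^j}\sum_{h\ge h_0}s^{-h}\sum_{z\ge0}(2/s)^z,
$$
which is at most $4s^{-22\cdot2^j-h_0}$. ∎

### C.4. The load of the overflow balls

**Lemma 7.** *On every run, the total size placed in any bin in Step 5 is at most $\kappa\big(J+\log(4s^2)\big)+1$.*

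*Proof.* Consider the run up to its last execution of Step 5, and fix a component $C$ at that time. It has at most $s$ balls and $s^2$ cells, and all levels are at most $J$.

For each cell $c\in C$ and each level $k$ that it has held, let $\psi_{c,k}$ be the last value of $\psi_c$ at that level. This is also its largest value at that level. Let $\Psi$ be the sum of all these values. Let $I$ be the total increase in the potentials $\psi_c$, $c\in C$, caused by Step 5.

Each potential starts at $1$, and each change of level divides it by more than $2$. The starting values of the potential of $c$ at its successive levels thus sum to at most $1+\frac12\sum_k\psi_{c,k}$. Subtracting starting values from last values gives
$$
I\ge\Psi/2-s^2.\tag{7}
$$

For an upper bound, let $(\alpha_{tc})$ be the fractional placements from (F3). Step 5 minimizes the increase, and $e^{p/\kappa}-1\le2p/\kappa$ for $0\le p\le1$. So ball $t$ contributes at most
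$$
\frac2\kappa\sum_{c\in\mathcal F(t)}\alpha_{tc}\,p_{tc}\,\psi_c
$$
to $I$, with the potentials evaluated just before it is placed.

At that moment every cell of $\mathcal F(t)$ has level $j_t-1$ or $j_t$. A cell at level $k$ therefore appears only in the terms of balls of levels $k$ and $k+1$. By (F3),
$$
I\le\frac2\kappa\cdot2(B+1)\,\Psi=\Psi/4.
$$
Together with (7), this gives $\Psi\le4s^2$. Hence $x_c\le\kappa\big(J+\log(4s^2)\big)$ for every cell, and in particular for the primary cell of each bin.

A non-primary cell $(i,r+1)$ receives at most $s$ balls, each of size below $1/(rs^2)$. There are at most $N$ components, so at most $Ns$ balls are placed in Step 5 overall. The non-primary cells of a bin therefore carry total size at most
$$
\sum_{r=1}^{Ns}\frac1{rs}\le\frac{1+\log(Ns)}s\le1.\qquad∎
$$

### C.5. Proof of Theorem 1

**Part (i).** We first bound the probability of halting.

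If the policy halts in Step 6, some origin reaches level $J+1$. By Lemma 6 and a union bound over the $N$ primary cells, this has probability at most $4Ne^{-44\ell}$.

If it halts in Step 4, some component has more than $\ell^3$ balls. Then either some bin receives more than $\ell^2$ large first proposals, or that component has at least $\ell$ origins. By (3) and Lemma 1, the first event has probability at most $Ne^{2\ell-\ell^2}$. By Lemma 6, the second has probability at most $4Ns^{-\ell}\le4Ne^{-12\ell}$.

Next, apply Lemma 1 to the first proposals that are not large, with sizes multiplied by $\ell$. With probability at least $1-Ne^{-12\ell}$, they have total size below $14$ in every bin.

Let $G$ be the event that this holds and that the policy never halts. Then
$$
\mathbb P(G^c)\le10Ne^{-12\ell}\le N^{-10}.
$$
On $G$, base loads are at most $D+1$, and Lemma 7 gives
$$
\mathrm{Max}^\pi\le D+16+\kappa\big(J+\log(4s^2)\big)=O(\log\log N).
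$$

Outside $G$, the same bound holds after adding $\sum_iY_i$, where $Y_i$ is the total size of all first proposals in bin $i$. By (1) and independence, $\mathbb E[Y_i^2]\le2$. The Cauchy–Schwarz inequality gives
$$
\mathbb E\Big[\mathbf 1_{G^c}\sum_iY_i\Big]\le N\sqrt{2N^{-10}}\le1,
$$
which proves the bound in expectation.

**Parts (ii) and (iii).** Fix $t$ and condition on $\theta_t=\theta$. The proposals of $t$ are independent of the state at the start of the period. Let $\tau$ be the number drawn, so that $\tau=m_{j_t}$ for an overflow ball and $\tau=1$ otherwise. Always $\tau\le m_J=O(N^8)$.

By (6), ball $t$ overflows with probability at most $s^{-48}$. If it overflows with $j_t\ge j\ge2$, then by (5) one of its first $m_{j-1}$ proposals had level at least $j$ at the start of the period. By Lemma 6 and independence, this has probability at most $m_{j-1}s^{-22\cdot2^j}$. Hence
$$
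\mathbb E[\tau\mid\theta_t=\theta]\le1+m_1s^{-48}+\sum_{j\ge2}m_jm_{j-1}s^{-22\cdot2^j}\le1+2s^{-40}\le1+\varepsilon_N.
$$
This proves (iii).

Given the initial state and the type, $\tau$ is a bounded stopping time for the i.i.d. proposals. The option selected is that of one of the first $\tau$ proposals. By Wald's identity,
$$
\mathbb P\big(A^\pi(t)=i\mid\theta_t=\theta\big)
\le\mathbb E\Big[\sum_{r\le\tau}\mathbf 1\{\text{proposal }r\text{ has option }i\}\,\Big|\,\theta_t=\theta\Big]
=q_t(i\mid\theta)\,\mathbb E[\tau\mid\theta_t=\theta].
$$
This proves (ii). ∎

## Appendix D. Proof of Theorem 2

Let $b_t=\min_{i\in[N]}p(\theta_t,i)$. If $\mathbb E[\mathrm{OPT}]=0$, every ball has a bin in which its size is zero, and there is nothing to prove. Otherwise fix $\lambda\ge2\,\mathbb E[\mathrm{OPT}]$ with $\lambda=O(\mathbb E[\mathrm{OPT}])$. The event $E=\{\mathrm{OPT}\le\lambda\}$ has probability at least $1/2$.

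**Constructing the plan.** Apply Lemma 3 to the type sequence. Then $\mathbb E[2^f]\le4$, so $\mathbb E[f]\le2$ by Jensen's inequality. Given the types, choose $y,z\in E$ attaining $f$.

Place the balls whose types agree with $y$ as in an optimal allocation for $y$. Place the remaining balls whose types agree with $z$ as in an optimal allocation for $z$. This turns away $f$ balls and has loads at most $2\lambda$.

Consequently, the algorithm of Shmoys and Tardos (1993), run with capacity $2\lambda$ and unit cost on the outside option only, defines a polynomial-time plan $\sigma$ of capacity $4\lambda$. It turns away at most two balls in expectation.

**Constructing the policy.** Run the escalation policy for $\sigma$. Whenever it selects the outside option, place the ball in a bin where its size is $b_t$, without recording this load in the policy's state. By Theorem 1(ii), the expected total size of these balls is at most
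$$
(1+\varepsilon_N)\,\mathbb E\Big[\sum_tb_t\mathbf 1\{A^\sigma(t)=0\}\Big]
\le(1+\varepsilon_N)\Big(2\lambda+\sum_t\mathbb E\big[b_t\mathbf 1\{b_t>\lambda\}\big]\Big).
$$

To bound the last sum, note that
$$
\mathrm{OPT}\ge\max_tb_t\ge\sum_tb_t\,\mathbf 1\{b_t>\lambda\}\,\mathbf 1\{b_u\le\lambda\text{ for all }u\ne t\}.
$$
The event in the second indicator is independent of $b_t$ and contains $E$. Taking expectations gives
$$
\sum_t\mathbb E\big[b_t\mathbf 1\{b_t>\lambda\}\big]\le2\,\mathbb E[\mathrm{OPT}]\le\lambda.
$$

These balls thus add at most $6\lambda$ to the expected maximum load. By Theorem 1(i), all other balls contribute $O(\lambda\log\log N)$. The running time is polynomial by Theorem 1(iii), as in Corollary 1. ∎
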